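\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30truemm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\bT}{\mathbb T}
\newcommand{\bA}{\mathbb A}\newcommand{\bM}{\mathbb M}\newcommand{\bW}{\mathbb W}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
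\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\sHom}{\mathcal Hom}\newcommand{\sEnd}{\mathcal End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\coh}{coh}\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\add}{add}\DeclareMathOperator{\ini}{in}

\title[NCCRs and affine braid group actions]{Noncommutative crepant resolutions and affine braid group actions for conical symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a conical symplectic singularity of any dimension. We attach a modification algebra of $R$ to each alcove of a periodic hyperplane arrangement. These algebras are derived equivalent to each other and to a sheaf of modification algebras on every $\Q$-factorial terminalization. If $R$ has a symplectic resolution, they are noncommutative crepant resolutions and come from tilting bundles. We prove that wall-crossing satisfies the braid relations. Hence a generalized affine braid group acts on the derived category of every conical symplectic resolution, as predicted by Bezrukavnikov and Okounkov. All the algebras are cut out, by finitely many polytopes, from a single torus-equivariant modifying module over a Cox ring.
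\end{abstract}

\maketitle

\section{Introduction}

Van den Bergh's noncommutative crepant resolutions \cite{VdB}, and the more general modification algebras of Iyama--Wemyss \cite{IW1}, are the objects of a noncommutative minimal model theory.

\begin{dfn}
Let $R$ be a normal Gorenstein domain. A reflexive $R$-module $N$ is \emph{modifying} if $\End_R(N)$ is a maximal Cohen--Macaulay $R$-module. Then $\End_R(N)$ is a \emph{modification algebra}. It is a \emph{noncommutative crepant resolution (NCCR)} if moreover $N\neq0$ and it has finite global dimension.
\end{dfn}

For compound Du Val threefolds, which are the one-parameter deformations of Kleinian singularities, this theory is very precise. There are modification algebras derived equivalent to all minimal models \cite{IW2}. They are indexed by the alcoves of an affine hyperplane arrangement, and the fundamental group of its complexified complement acts on the derived category \cite{IW3,DW}. Hirano \cite{Hir} recently carried parts of the theory to non-Gorenstein threefolds, by descending equivariant modifying modules along a finite cover. In higher dimensions much less is known.

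The higher-dimensional analogues of Kleinian singularities are the \emph{conical symplectic singularities}. Such a singularity is a normal graded domain $R=\bigoplus_{i\ge0}R_i$, of finite type over $R_0=\C$, whose smooth locus carries a symplectic form of weight $\ell>0$ that extends to a regular form on a resolution. For these the following is expected.

\begin{conj}[Bezrukavnikov--Okounkov, cf.\ \cite{ABM,Bog}]\label{conj}
Let $X\to\Spec R$ be a conical symplectic resolution. There is a $\Pic X$-periodic hyperplane arrangement $\cH$ in $H^2(X,\R)$ whose alcoves index NCCRs of $R$, and wall-crossing defines an action of
\[
\pi_1\bigl((H^2(X,\C)\setminus\cH_\C)/\Pic X\bigr)
\]
on $\Db(\coh X)$ which extends the action of $\Pic X$.
\end{conj}

Results of this kind are known for particular families: Springer resolutions and Slodowy slices \cite{BR,ABM}, quotients of quasi-symmetric representations \cite{SV,HLS,HH}, and Coulomb branches \cite{Web}. We prove Conjecture \ref{conj} in general, and we extend it to singularities with no symplectic resolution. As in \cite{Hir}, we descend an equivariant modifying module from a cover. Our cover is a Cox ring, so the group is a torus and finitely many weights have to be selected.

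\subsection{Windows}
Fix a conical symplectic singularity $R$ and a $\Q$-factorial terminalization $X\to\Spec R$. Put $\h=H^2(X_{\rm reg},\C)$ and assume $\h\neq0$. Let $\cX\to\h$ be the universal Poisson deformation of $X$, and put $\cR=H^0(\cX,\cO)$. Let $P$ be the lattice of divisor classes of $\cR$ that are Cartier on every $\Q$-factorial terminalization of $\Spec\cR$. If $X$ is smooth, then $P=\Pic X$.

The space $V=P\otimes\R$ is divided by finitely many linear hyperplanes, the \emph{walls}, into open \emph{chambers} $\sigma$. The chambers are the ample cones of the terminalizations $\cX_\sigma$ of $\Spec\cR$. The central fibres $X_\sigma$ run through all terminalizations of $\Spec R$. The \emph{Cox cover} is the $P$-graded ring
\[
\Gamma=\bigoplus_{\chi\in P}H^0(\cX,\cL_\chi),\qquad\Gamma_0=\cR .
\]

Suppose we are given graded reflexive $\Gamma$-modules $M_1,\dots,M_s$ and full-dimensional convex polytopes $\nabla_1,\dots,\nabla_s\subset V$ whose facets are parallel to walls. Let $\cH$ consist of the $P$-translates of the hyperplanes spanned by the facets. An \emph{alcove} is a component of $V\setminus\cH$. For alcoves $C$ and $D$, put
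\[
M_C=\bigoplus_{(i,\chi)\,:\,C\subset\nabla_i+\chi}M_i(\chi),\qquad N_C=(M_C)_0,\qquad
\Lambda_C=\End_\cR(N_C),\qquad T_{CD}=\Hom_\cR(N_C,N_D).
\]
Let $\cM$ and $\cM_C$ be the sheaves on $\cX_\sigma$ defined by $M=\bigoplus M_i$ and $M_C$. Put $\cA_\sigma=\sEnd(\cM)$ and $\cV_C=\sHom(\cM,\cM_C)$. A chamber $\sigma$ co-orients every member of $\cH$. We write $C\le_\sigma D$ if $D$ is on the positive side of every hyperplane that separates $C$ and $D$. A bar denotes restriction to the fibre over $0\in\h$.

\begin{thm}\label{main 1}
There exist $M_i$ and $\nabla_i$ as above with the following properties, for all chambers $\sigma$ and all alcoves $C,D$.
\begin{itemize}
\item[$(1)$] $M$ is a modifying $\Gamma$-module. The algebras $\Lambda_C$ and $\bar\Lambda_C$ are modification algebras of $\cR$ and $R$.
\item[$(2)$] $\cV_C$ is a tilting object. It gives equivalences
\[
\Db(\coh\cA_\sigma)\simeq\Db(\fmod\Lambda_C),\qquad\Db(\coh\bar\cA_\sigma)\simeq\Db(\fmod\bar\Lambda_C).
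\]
\item[$(3)$] If $C\le_\sigma D$, then $\Ext^{j}_{\cA_\sigma}(\cV_C,\cV_D)=0$ for $j>0$.
\item[$(4)$] If $X$ is smooth, then $\cM_C$ and $\bar\cM_C$ are tilting bundles on $\cX_\sigma$ and $X_\sigma$, and $\Lambda_C$ and $\bar\Lambda_C$ are NCCRs.
\end{itemize}
\end{thm}

\begin{ex}
For $X=T^*\mathbb P^{m-1}$, the ring $\Gamma$ is a polynomial ring in $m$ variables of degree $1$ and $m$ variables of degree $-1$. One can take $M=\Gamma$ and $\nabla=[0,m]$. Then $\cM_C$ is a sum of $m$ consecutive line bundles.
\end{ex}

\subsection{Affine braid group actions}
Put $\mathsf K=(\h\setminus\cH_\C)/P$. For each chamber $\sigma$, it contains the open set $\mathsf K_\sigma=(V+\sqrt{-1}\,\sigma)/P$, whose fundamental group is $P$.

\begin{thm}\label{main 2}
The functors $\RHom_{\Lambda_C}(T_{CD},-)$ are equivalences, and they define an action of the fundamental groupoid of $\mathsf K$ on the categories $\Db(\fmod\Lambda_C)$.
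\begin{itemize}
\item[$(1)$] Over $\mathsf K_\sigma$ this is the category $\Db(\coh\cA_\sigma)$, with $P$ acting through the tensor product with line bundles.
\item[$(2)$] Each wall is parallel to a member of $\cH$ around which the monodromy has infinite order.
\end{itemize}
The same holds on the central fibre. In particular, Conjecture \ref{conj} is true.
\end{thm}

So the flop functors between all the resolutions, and the line bundles on each of them, belong to one local system of categories.

\subsection{Equivariant NCCRs}
The construction is compatible with finite symmetries. In \cite{Hir} the existence of an equivariant NCCR is a hypothesis. For symplectic resolutions it always holds.

\begin{cor}\label{main 3}
Assume that $X$ is smooth.
\begin{itemize}
\item[$(1)$] Let $W$ be the Namikawa Weyl group. One can choose $\cH$ to be $W$-stable, so that the action on $\Db(\coh X)$ extends to the extended affine braid group $\pi_1^{\rm orb}(\mathsf K/W)$.
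\item[$(2)$] Let $G$ be a finite group of symplectic automorphisms of $X$ commuting with $\Gm$. Then $R$ has a $G$-equivariant NCCR, and $R^G$ has an NCCR.
\end{itemize}
\end{cor}

\begin{rem}
The full form of Conjecture \ref{conj} in \cite{ABM} also relates the action to the quantum connection and to stability conditions. We do not prove those assertions. When $X$ is singular, we do not know whether the modules $N_C$ are maximal modifying.
\end{rem}

\subsection{Method and earlier work}
The idea of obtaining tilting bundles by splitting a quantization in characteristic $p$, and then lifting them to characteristic zero, is due to Bezrukavnikov and Kaledin \cite{BK,Ka2}. Kaledin's paper treats one tilting bundle on a smooth $X$. It relies on a formula that was later corrected in \cite{BV}; see also \cite{Lo2}. Losev \cite{Lo1} used the method on singular terminalizations of quotient singularities. The plan of deriving Conjecture \ref{conj} from quantizations appears in \cite{ABM,Bog}. It requires that the tilting bundle change only across boundedly many hyperplanes as the quantization parameter varies. To our knowledge this was available only for explicit families.

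We obtain it by quantizing $\Gamma$ instead of $X$. The number of simple modules of this quantization is bounded independently of $p$. The weights of each simple module fill out a polytope as $p\to\infty$. These polytopes take the place of the zonotope of \cite{SV,HLS}.

\subsection{Notation}
Modules are right modules, and $\add N$ denotes the summands of finite direct sums of copies of $N$. The $d$-th shift of a graded module is $M(d)$. A hat denotes completion at the origin. Group actions on categories are taken up to isomorphism of functors.

\section{The Cox cover}

Throughout this section the notation is that of the introduction.

\subsection{The universal deformation}
We use the following results of Namikawa \cite{Na1,Na2,Na3}. See \cite[\S2]{BPW} for a summary, and \cite{BST} for singular $X$.
\begin{itemize}
\item[(N1)] $\cX\to\h$ is a locally trivial $\Gm$-equivariant deformation, and linear functions on $\h$ have weight $\ell$. The smooth locus $\cX^\circ$ has complement of codimension at least four. It carries a relative symplectic form $\omega$ of weight $\ell$.
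\item[(N2)] $\cR$ is positively graded, Gorenstein with rational singularities, and flat over $\C[\h]$ with central fibre $R$. The map $\cX\to\Spec\cR$ is projective, small and crepant.
\item[(N3)] $\Cl(\cR)\otimes\C=\h$, and the class of $\omega$ on the fibre over $h\in\h$ is $h$.
\item[(N4)] The ample cones of the $\cX_\sigma$ are the chambers of a finite rational arrangement. Each $\cX_\sigma$ is a universal Poisson deformation of the terminalization $X_\sigma$. If $X$ is smooth, so is every $\cX_\sigma$.
\end{itemize}
By the base point free theorem, nef line bundles on $\cX_\sigma$ are semiample. Hence $P$ is torsion free, and $\Gamma$ is a finitely generated normal domain.

Put $Y=\Spec\Gamma$ and $\bT=\Hom(P,\Gm)$. The locus $Y_\sigma\subset Y$ where some function of degree in $\sigma$ does not vanish is a $\bT$-torsor over $\cX_\sigma$. It has the same functions as $Y$, so its complement has codimension at least two.

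Linearizing a basis of $P$ gives an action of $\wt\bT=\bT\times\Gm$ on $Y$, that is, a grading by $\wt P=P\oplus\Z$. The degree zero part is $\C$, and there are no homogeneous units of nonzero degree. So the degrees span a strictly convex cone. The elements of nonzero degree generate a maximal ideal $\m$, the \emph{origin}.

\subsection{The symplectic form}
Let $U\subset Y$ be the smooth locus.

\begin{lem}\label{codim}
$Y\setminus U$ has codimension at least four.
\end{lem}
\begin{proof}
By (N1) this holds inside each $Y_\sigma$. Take a point outside all $Y_\sigma$. The degrees of the homogeneous functions that do not vanish there form a monoid which avoids all chambers. It therefore lies in a wall $\ker\alpha$. So it suffices to bound $F=F^+\cap F^-$, where $F^\pm$ is the zero set of $\Gamma_{\pm\alpha>0}$. Each $F^\pm$ misses some $Y_\sigma$, so it has codimension at least two.

The set $F$ embeds in $\Spec\Gamma_{\alpha=0}$. Consider the fibre of $\Proj\Gamma_{\alpha\geq0}\to\Spec\Gamma_{\alpha=0}$ over $x\in F$. Suppose that it is finite, and choose $f$ of positive $\alpha$-degree vanishing nowhere on it. By properness, $F^+=\{f=0\}$ near $x$. This is impossible for a set of codimension two. So the fibre has positive dimension. The cone over it lies in $F^-$, and these cones are disjoint for distinct $x$. Hence $\dim F\le\dim F^--2\le\dim Y-4$.
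\end{proof}

The next statement is the several-variable form of Kaledin's twistor construction \cite[\S2.1]{Ka2}.

\begin{prop}\label{symp}
There is a $\bT$-invariant $1$-form $\eta$ on $U$, of weight $\ell$, such that $d\eta$ is symplectic. Hence $Y$ is Gorenstein with rational singularities, and it has finitely many symplectic leaves.
\end{prop}
\begin{proof}
Let $\chi_j$ be a basis of $P$, and let $h_j$ be the dual coordinates on $\h$. By (N1) and (N2) we have $H^1(\cX^\circ,\cO)=H^2(\cX^\circ,\cO)=0$, and the $\cR$-modules $H^0(\cX^\circ,\Omega^2_{/\h})$ and $H^1(\cX^\circ,\Omega^1_{/\h})$ are finitely generated. So the weights of $H^2_{\rm dR}(\cX^\circ/\h)$ are bounded below. The Gauss--Manin connection lowers weights, so it is locally nilpotent and this module is free over $\C[\h]$. The identity $[\omega]=\sum h_jc_1(\cL_{\chi_j})$ can therefore be checked on general fibres, where it is (N3).

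Since $H^1(\cX^\circ,\cO)=0$, the identity also holds in $\mathbb H^2(\Omega^{\ge1}_{/\h})$. Take an affine cover, with fibre coordinates $z^j_a$ on the torsor over its $a$-th member. Then there are relative $1$-forms $\eta_a$ with $d\eta_a=\omega$ such that, with a suitable sign convention, the forms $\eta_a+\sum_jh_j\,d\log z_a^j$ glue. The resulting relative form lifts to an invariant absolute form $\eta$, because the obstruction lies in $H^1(\cX^\circ,\cO)\otimes\h^*=0$. We keep its component of weight $\ell$.

Locally $d\eta=\wt\omega+\sum dh_j\wedge d\log z^j_a$, where $\wt\omega$ is a $2$-form on $\cX^\circ$ lifting $\omega$. This is nondegenerate. We have worked off a set of codimension two in $U$, so $\eta$ extends to $U$ and $d\eta$ stays nondegenerate.

By Lemma \ref{codim} and Flenner's theorem \cite{Fle}, $d\eta$ extends to a resolution of $Y$. Thus $Y$ has symplectic singularities. The last assertions follow from \cite{Bea} and \cite[Theorem 2.3]{Ka1}.
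\end{proof}

\subsection{Reduction modulo $p$}
Choose a smooth $\Z$-subalgebra $O\subset\C$ over which all the above data are defined and flat. We enlarge it finitely many times below. Consider homomorphisms $O\to k$ with maximal kernel, where $k$ is algebraically closed of characteristic $p>2$.

For each $\sigma$, fix $\xi\in P\cap\sigma$ such that $L=\cL_\xi$ is very ample over $\cR$, and fix $e>\dim\cX$. By Serre's theorems, over $O$ there are integers $0<a_1<\dots<a_e$ and exact sequences of vector bundles on $\cX_\sigma$
\begin{equation}\label{res}
0\to\cK_j\to(L^{-a_j})^{\oplus r_j}\to\cK_{j-1}\to0,\qquad\cK_0=\cO,\qquad H^{>0}(\cK_{j-1}\otimes L^{a_j})=0 .
\end{equation}
These properties persist over $k$.

\begin{lem}\label{uniform}
There are a constant $c$ and elements $\chi_\sigma\in P\cap\sigma$ such that the following hold for every $k$.
\begin{itemize}
\item[$(1)$] $\Gamma_k$ is a normal, Gorenstein, Frobenius split domain. We have $H^j(U_k,\cO)=H^j(U_k,\cO/\cO^p)=0$ for $j=1,2$.
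\item[$(2)$] $H^{j}(\cX_{\sigma,k},\cL_\mu)=0$ for $j>0$ and $\mu\in P\cap(\sigma\cup\{0\})$.
\item[$(3)$] $\Gamma_{k,\mu}\Gamma_{k,\nu}=\Gamma_{k,\mu+\nu}$ for $\mu,\nu\in P\cap(\chi_\sigma+\bar\sigma)$.
\item[$(4)$] $\dim_k\Gamma_k/(\m^{[p]}+\{\Gamma_k,\Gamma_k\})\le c$. Here $\m^{[p]}$ is the Frobenius power of $\m$, and $\{\Gamma_k,\Gamma_k\}$ is the span of the Poisson brackets.
\end{itemize}
\end{lem}
\begin{proof}
(1) Gorenstein rational singularities are Frobenius split modulo almost all primes \cite{Har}. Lemma \ref{codim} gives the vanishing for $\cO$. The sheaf $\cO/\cO^p$ is a direct summand of $\cO$.

(2) The case $\mu=0$ spreads out from (N2). For $\mu\in\sigma$, a graded splitting embeds the group in $H^j(\cL_{p^m\mu})$. This vanishes for $m\gg0$.

(3) The rational cone $\bar\sigma$ is generated by globally generated line bundles. So multigraded Serre vanishing applies, over $O$, to the ideal of the diagonal in $\cX_\sigma\times_O\cX_\sigma$ twisted by $\cL_\mu\boxtimes\cL_\nu$. It gives surjectivity of multiplication over $O$, and hence over $k$.

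(4) We combine the $D$-module of Etingof--Schedler \cite{ES} with a Gr\"obner degeneration as in \cite{SST}. Write $\Gamma=\C[x_1,\dots,x_N]/I$ with $\m=(x_1,\dots,x_N)$, and let $\mathcal D$ be the Weyl algebra of $\C^N$. Let $J\subset\mathcal D$ be the right ideal generated by $I$ and by lifts of the vector fields $\{x_i,-\}$. The characteristic variety of $\mathcal D/J$ lies in the union of the conormal bundles of the finitely many leaves. So $\mathcal D/J$ is holonomic.

Grade $\mathcal D$ by $\Z^N$, ordered lexicographically. Let $\ini J$ be the span of the lowest homogeneous components of the elements of $J$. The Bernstein filtration is by graded subspaces, so $\mathcal D/\ini J$ grows no faster than $\mathcal D/J$ and is also holonomic. Left multiplication by $\theta_j=x_j\partial_j$ preserves the graded right ideal $\ini J$. A holonomic module has a finite-dimensional endomorphism algebra. Hence $b_j(\theta_j)\in\ini J$ for some monic polynomial $b_j$. Choose $u_j\in J$ with this lowest component, and enlarge $O$ so that $u_j$ lies in the corresponding ideal over $O$.

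Then $u_j(x^a)$ vanishes in the quotient in (4). It equals $b_j(a_j)x^a$ plus higher monomials. So the quotient is spanned by the monomials $x^a$ with $0\le a_j<p$ and $b_j(a_j)=0$ in $k$ for all $j$. We may take $c=\prod\deg b_j$.
\end{proof}

\section{An equivariant modifying module in characteristic $p$}

In this section $k$ is an algebraic closure of $\mathbb F_p(z)$, equipped with a map $O\to k$ as above. Let $K$ be an algebraic closure of $k(\!(\hbar)\!)$, and put $2n=\dim Y$. We write $\Gamma^p\subset\Gamma_k$ for the subring of $p$-th powers, and $\m^p$ for its origin. We regard $K$ as an $O$-algebra through $O\to k$ followed by Frobenius. Then
\[
Z:=\Gamma^p\otimes_kK=\Gamma_K .
\]
Let $\wh U\subset\Spec\wh Z$ be the preimage of $U_K$. An element of a torus is called \emph{generic} if distinct characters take distinct values on it. Generic elements exist over $k$, and they are Zariski dense.

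\subsection{Quantization}
By Lemma \ref{uniform}\,(1), the following theorem applies to $U_k$.

\begin{thm}[{\cite{BK}, \cite[\S1.4 and Theorem 1]{BV}}]\label{BK}
Let $(U,d\eta)$ be a smooth symplectic variety of dimension $2n$ over $k$, with $H^j(\cO)=H^j(\cO/\cO^p)=0$ for $j=1,2$. There is a sheaf $\cO_\hbar$ of $\cO^p[\![\hbar]\!]$-algebras, locally free of rank $p^{2n}$, with the following properties.
\begin{itemize}
\item[$(1)$] $\cO_\hbar/\hbar=\cO$, the operation $\hbar^{-1}[-,-]$ induces the Poisson bracket, and $\cO_\hbar[\hbar^{-1}]$ is Azumaya.
\item[$(2)$] Up to isomorphism, $\cO_\hbar$ is the unique Frobenius-constant quantization that is compatible with the class of $\eta$ modulo exact forms and has a $\Z/2$-equivariant structure. In particular, an automorphism of $U$ preserving this class lifts to $\cO_\hbar$, acting naturally on $\cO^p[\![\hbar]\!]$.
\item[$(3)$] Let $D_{\eta}$ be the central reduction, along the graph of $\eta$, of the Rees algebra of crystalline differential operators. Then $(\cO_\hbar\otimes D_\eta^{\rm op})[\hbar^{-1}]\cong\sEnd(E)[\hbar^{-1}]$ for a locally free $\cO^p[\![\hbar]\!]$-module $E$.
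\end{itemize}
\end{thm}

Put $A=H^0(U_k,\cO_\hbar)$. Since $H^1(U_k,\cO)=0$, this algebra is $\hbar$-torsion free and $A/\hbar=\Gamma_k$. So $A$ is a finitely generated maximal Cohen--Macaulay $\Gamma^p[\![\hbar]\!]$-module. The natural map $\Gamma^p[\![\hbar]\!]\to\wh Z$ is flat, and we put
\[
\bA=A\otimes_{\Gamma^p[\![\hbar]\!]}\wh Z .
\]

\begin{lem}\label{count}
$\bA$ has at most $c$ simple modules.
\end{lem}
\begin{proof}
Consider the finitely generated $k[\![\hbar]\!]$-module $H=A/(\m^pA+\hbar^{-1}[A,A])$. Its reduction modulo $\hbar$ is the space in Lemma \ref{uniform}\,(4), so $\dim_KH\otimes K\le c$. The characters of the simple $\bA$-modules are linearly independent functionals on $H\otimes K$.
\end{proof}

We will use the following standard algebraization argument twice.

\begin{lem}\label{alg}
Let $\varpi$ be a uniformizer of $k[\![\hbar]\!]$ or of the ring of Witt vectors of $K$. Let $\cG_m$ be a compatible system of vector bundles on the reductions of $U$ modulo $\varpi^m$. Then the image of $\varprojlim H^0(\cG_m)$ in $H^0(\cG_1)$ is a finitely generated module that restricts to $\cG_1$ on $U$.
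\end{lem}
\begin{proof}
By Lemma \ref{codim}, $H^0(\cG_1)$ and $H^1(\cG_1)$ are finitely generated, and the latter is supported outside $U$. The images of $H^0(\cG_m)\to H^0(\cG_1)$ form a decreasing chain. The kernels of $\varpi^{m-1}\colon H^1(\cG_1)\to H^1(\cG_m)$ form an increasing chain with the same successive quotients. So both chains stabilize, and the system $H^0(\cG_m)$ is Mittag-Leffler. The claim follows.
\end{proof}

\subsection{Splitting}
Descent statements like the next one were proved by Kubrak--Travkin \cite{KT}. We need only a simple case.

\begin{lem}\label{cartier}
Let $B$ be the completion of $\Gamma_k\otimes_kK$ at the origin, and let $U_B\subset\Spec B$ be the preimage of $U$. Let $\mathsf C$ be the Cartier operator. Every $1$-form on $U_B$ equals $\gamma-\mathsf C\gamma$ for some closed $1$-form $\gamma$.
\end{lem}
\begin{proof}
Put $N=H^0(U_B,\Omega^1)$ and $N_0=B\,dB$. We have $H^1(U_B,\cO)=H^2(U_B,\cO)=0$. Hence $\mathsf C$ identifies the closed forms modulo $dB$ with $N$. Its inverse induces a $p$-linear endomorphism $\varphi$ of the finitely generated module $N'=N/N_0$.

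The map $\varphi-1$ is surjective on $N'/\m N'$, since $K$ is algebraically closed. Moreover, $\varphi$ is topologically nilpotent on $\m N'$. So $\varphi-1$ is surjective on $N'$, and it remains to treat a form $a\,db$. By Hensel's lemma we can solve $b^{p-1}u^p-u=a$ in $B$. Take $\gamma=u^pb^{p-1}db$.
\end{proof}

\begin{prop}\label{split}
$\bA\cong\End_{\wh Z}(\bM)$ for a modifying $\wh Z$-module $\bM$, which is locally free on $\wh U$.
\end{prop}
\begin{proof}
Let $\mathfrak p\not\ni\hbar$ be a height one prime of $\Gamma^p[\![\hbar]\!]$. Since $\hbar$ is in the Jacobson radical, the divisor of $\mathfrak p$ meets $\hbar=0$ in a divisor of $Y_k$. That divisor meets $U_k$. So $A_{\mathfrak p}$ is Azumaya by Theorem \ref{BK}\,(1). Hence $\bA$ is maximal Cohen--Macaulay, and it is Azumaya in codimension one.

By Lemma \ref{alg}, $H^0(U_k,E)$ is a finitely generated $\Gamma^p[\![\hbar]\!]$-module of rank $p^{3n}$. By Theorem \ref{BK}\,(3), $A$ and $D_\eta$ therefore have the same Brauer class over the fraction field of $\Gamma^p[\![\hbar]\!]$.

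Over $K$, modules over $D_\eta$ are flat connections whose $p$-curvature is a fixed multiple of the Frobenius twist of $\eta$. By Lemma \ref{cartier}, there is such a connection $d+\gamma$ on $\cO_{U_B}$. It has rank $p^{2n}$ over $\wh Z$, which is the degree of $D_\eta$. So $D_\eta$, and hence $\bA$, splits over the fraction field of $\wh Z$.

It follows that $\bA$ is a maximal order in a matrix algebra. By \cite[\S4]{AG}, it is the endomorphism algebra of a reflexive module $\bM$. By \cite[Theorem 4.4]{AG}, $\bM$ is free at every regular point, because $\bA$ is free there.
\end{proof}

\subsection{Gradings}
A $P$-grading of a complete module means a product decomposition. The direct sum of the components is a finitely generated graded module over the ring obtained by completing only in degree zero. Completion recovers the original module, and we pass freely between the two.

Let $t\in\bT(k)$ be generic. By Theorem \ref{BK}\,(2), it lifts to an automorphism of $A$. Let $\phi$ be the semisimple part of this automorphism on the completion $\wh A$ at $(\m^p,\hbar)$. This is a $k[\![\hbar]\!]$-algebra automorphism with eigenvalues $\chi(t)$, $\chi\in P$. Its eigenspaces $A_\chi$ define a grading of $\wh A$, and hence of $\bA$. We have
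\[
A_\chi/\hbar=\Gamma_{k,\chi}\otimes_{\cR_k}\wh\cR_k ,
\]
and the central subspace $Z_\chi$ of $\bA$ lies in degree $p\chi$.

The next lemma is a multigraded form of the fact that rigid modules are gradable \cite{KMV}.

\begin{lem}\label{gradable}
Let $N$ be a reflexive $\wh Z$-module, locally free on $\wh U$, with $H^1(\wh U,\sEnd N)=0$. Then $N$ is the completion of a $\wt P$-graded $Z$-module.
\end{lem}
\begin{proof}
The hypothesis gives $\Ext^1(N,N)=0$. Over $\wh Z\,\wh\otimes\,K[\wt\bT]$, consider the family $\tau^*N$, $\tau\in\wt\bT$, and the constant family $N$. Both are flat over $\wt\bT$. Since $\Ext^1(N,N)=0$, the identity at $\tau=1$ extends to all infinitesimal neighbourhoods of $1$. By the Artin--Rees lemma it extends to a homomorphism between the two families.

This homomorphism is surjective, and hence bijective, for $\tau$ in a dense open set. Choose a generic $\tau$ in this set. The semisimple part of the resulting semilinear automorphism of $N$ has eigenvalues in finitely many cosets of $\wt P(\tau)$. Its eigenspaces give the grading.
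\end{proof}

\begin{prop}\label{structure}
There are $\wt P$-graded reflexive $Z$-modules $M_1,\dots,M_s$, with $s\le c$, and nonzero finite-dimensional $P$-graded vector spaces $S_1,\dots,S_s$, such that
\[
\bA\cong\End_{\wh Z}\Bigl(\bigoplus_i\wh M_i\otimes S_i\Bigr)
\]
as $P$-graded algebras. Here $(M_i)_\chi$ is placed in degree $p\chi$. The $S_i$ are the simple $\bA$-modules.
\end{prop}
\begin{proof}
Lemma \ref{gradable} applies to the indecomposable summands of $\bM$, because $\bA$ is Cohen--Macaulay. Write the distinct ones as $\wh M_1,\dots,\wh M_s$. Then $s\le c$ by Lemma \ref{count}. The lemma also applies to reflexive modules of rank one. So $\bT(K)$ fixes the isomorphism class of $\bM$, and it acts trivially on $\Cl\wh Z$.

By Morita theory, $\phi$ is induced by a semilinear isomorphism $\bM\to(\bM\otimes I)^{**}$, with $I$ reflexive of rank one. Taking determinants shows that $I$ is torsion in $\Cl\wh Z$. So some power $\phi^m$ is conjugation by a semilinear automorphism $\psi$ of $\bM$. We may replace $\psi$ by its semisimple part. Its eigenvalues lie in a single coset of $P(t^m)$, since there are nonzero maps between any two nonzero summands of $\bM$. Thus $\bM$ has a $P$-grading that induces the grading of $\bA$.

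Let $N$ be a graded-indecomposable summand of $\bM$. Its identity is a sum of maps factoring through the $\wh M_i$. Taking components of degree zero, it is a sum of graded maps factoring through shifts of the $\wh M_i$. The ring of graded endomorphisms of $N$ is local, so $N$ is a shift of some $\wh M_i$. This gives the decomposition.
\end{proof}

\section{Windows}

We keep the notation of the previous section. Let $\Omega_i\subset P$ be the set of degrees that occur in $S_i$.

\subsection{The sheaves $\cE_\lambda$}
Let $\cM_i$ be the sheaf on $\cX_{\sigma,K}$ defined by $M_i$. For $\lambda\in P$, the components of $\bM$ with degree in $\lambda+pP$ form a graded $\wh Z$-module. It corresponds to the sheaf
\begin{equation}\label{E}
\cE_\lambda=\bigoplus_{i,\chi}(\cM_i\otimes\cL_\chi)\otimes S_{i,\lambda-p\chi}.
\end{equation}
Thus $\cE_{\lambda+p\chi}=\cE_\lambda\otimes\cL_\chi$. The summand $\cM_i\otimes\cL_\chi$ occurs in $\cE_\lambda$ exactly when $\lambda/p\in\chi+\Omega_i/p$.

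Put $\cM=\bigoplus\cM_i$ and $\cA_\sigma=\sEnd(\cM)$. Let $\cV_\lambda=\sHom(\cM,\cE_\lambda)$, which is a locally projective $\cA_\sigma$-module. Let $\wh\cX_\sigma$ be the base change of $\cX_{\sigma,K}$ to $\wh\cR_K$.

\begin{prop}\label{Elambda}
Let $\lambda\in P$, and let $\xi$ and $a_e$ be as in \eqref{res}.
\begin{itemize}
\item[$(1)$] $H^j(\cX_{\sigma,K},\sHom(\cE_\lambda,\cE_{\lambda+\mu}))=0$ for $j>0$ and $\mu\in P\cap(\sigma\cup\{0\})$.
\item[$(2)$] A complex of $\cA_\sigma$-modules on $\wh\cX_\sigma$, with quasi-coherent cohomology, is zero if it is right orthogonal to $\cV_{\lambda-\xi},\cV_{\lambda-2\xi},\dots,\cV_{\lambda-a_e\xi}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\cX^\hbar$ be the base change of the Frobenius twist of $\cX_{\sigma,k}$ to $\wh\cR^{\,p}_k[\![\hbar]\!]$. It is projective over this complete local ring, so all its closed points lie on $\hbar=0$. The graded module $\bigoplus_\chi A_{\mu+p\chi}$ defines an $\hbar$-torsion free coherent sheaf $\cG_\mu$ on $\cX^\hbar$. The reduction of $\cG_\mu$ modulo $\hbar$ is the Frobenius pushforward of $\cL_\mu$. By Proposition \ref{structure}, its pullback along the flat map $\wh\cX_\sigma\to\cX^\hbar$ is
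\[
\bigoplus_{\lambda\in P/pP}\sHom(\cE_\lambda,\cE_{\lambda+\mu}).
\]

(1) By Lemma \ref{uniform}\,(2) and Nakayama's lemma, $H^j(\cG_\mu)=0$. Flat base change gives the vanishing on $\wh\cX_\sigma$. The groups in (1) are finitely generated graded $\cR_K$-modules, so they vanish as well.

(2) Suppose that $\cL_\chi$ is globally generated. Near any closed point of $\cX^\hbar$, some element of $A_\chi$ is invertible modulo $\hbar$, and hence invertible. Such classes $\chi$ generate $P$. So all $\cE_\lambda$ are locally isomorphic on $\wh\cX_\sigma$. Every $\cM_i$ is a summand of one of them. Hence each $\cV_\lambda$ is locally a projective generator.

The sequences \eqref{res} splice to a complex of graded free $\Gamma_k$-modules. We lift it, one step at a time, to a complex
\[
\wh A(-a_e\xi)^{\oplus r_e}\to\dots\to\wh A(-a_1\xi)^{\oplus r_1}\to\wh A\to0 .
\]
Suppose that the first $j-1$ maps have been lifted. By Nakayama's lemma, the lifted complex is exact over $Y_\sigma$, and its last kernel is an $\hbar$-torsion free deformation of $\cK_{j-1}$. Since $H^1(\cK_{j-1}\otimes L^{a_j})=0$, the sections of degree $a_j\xi$ lift to this kernel. They extend across $Y\setminus Y_\sigma$, because $A$ is Cohen--Macaulay. This gives the $j$-th map.

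The complex is locally split over $Y_\sigma$. Tensor it with $\bM$, take the degrees in $\lambda+pP$, and apply $\sHom(\cM,-)$. We obtain an exact sequence on $\wh\cX_\sigma$
\[
0\to\cK\to\cV_{\lambda-a_e\xi}^{\oplus r_e}\to\dots\to\cV_{\lambda-a_1\xi}^{\oplus r_1}\to\cV_\lambda\to0 .
\]
Its class lies in $H^e(\sHom_{\cA_\sigma}(\cV_\lambda,\cK))=0$. So $\cV_\lambda$ belongs to the thick subcategory generated by the objects in (2).

By induction this subcategory contains $\cV_{\lambda+j\xi}$ for all $j\ge0$. In particular it contains $\cV_\lambda\otimes L^j$ for all $j\ge0$. These objects have no nonzero right orthogonal, since $L$ is very ample and $\cV_\lambda$ is a local generator.
\end{proof}

\subsection{The polytopes}
Fix a norm on $V$.

\begin{lem}\label{interval}
\begin{itemize}
\item[$(1)$] The diameter of $\Omega_i/p$ is bounded independently of $p$.
\item[$(2)$] Let $\lambda,\mu\in\Omega_i$ and $\nu\in P$. If $\nu-\lambda$ and $\mu-\nu$ lie in $\chi_\sigma+\bar\sigma$, then $\nu\in\Omega_i$.
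\end{itemize}
\end{lem}
\begin{proof}
(1) The graded algebra $\bA/\m\bA$ surjects onto $\End_K(S_i)$. It is spanned by lifts of the monomials in fixed homogeneous generators of $\Gamma$ with all exponents less than $p$.

(2) Lemma \ref{uniform}\,(3) and Nakayama's lemma give $A_{\mu-\lambda}=A_{\mu-\nu}A_{\nu-\lambda}$. Since $S_i$ is simple, some element of $A_{\mu-\lambda}$ maps $S_{i,\lambda}$ nontrivially to $S_{i,\mu}$. This map is a sum of maps that factor through $S_{i,\nu}$.
\end{proof}

Now let $p$ vary. After shifting each $M_i$, we may assume that the sets $\Omega_i/p$ lie in a fixed ball. Since $s\le c$, there is an infinite sequence of primes along which $s$ is constant and each $\Omega_i/p$ converges, in the Hausdorff metric, to a compact set $\nabla_i$. From now on $p$ runs through this sequence.

\begin{prop}\label{polytope}
\begin{itemize}
\item[$(1)$] Each interior point of $\nabla_i$ has a neighbourhood $\mathcal N$ such that $P\cap p\mathcal N\subset\Omega_i$ for $p\gg0$.
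\item[$(2)$] Either $\nabla_i$ lies in finitely many hyperplanes, or it is a full-dimensional convex polytope whose facets are parallel to walls.
\end{itemize}
\end{prop}
\begin{proof}
Suppose that $a,b\in\nabla_i$, and that $x-a$ and $b-x$ lie in a chamber $\sigma$. Approximate $a$ and $b$ by points of $\Omega_i/p$. By Lemma \ref{interval}\,(2), $x$ has a neighbourhood as in (1). This proves (1), since every interior point is of this form. It also shows that
\begin{equation}\label{star}
a,b\in\nabla_i,\quad x-a\in\sigma,\quad b-x\in\sigma\quad\Longrightarrow\quad x\in\operatorname{int}\nabla_i .
\end{equation}

Suppose that $\nabla_i$ has empty interior. By \eqref{star}, the difference of any two of its points lies in a wall. So $\nabla_i$ lies in finitely many hyperplanes.

Otherwise let $a\in\nabla_i$ and $b\in\operatorname{int}\nabla_i$. Perturb $b$ so that $b-a$ lies in a chamber. Then \eqref{star} and closedness give $[a,b]\subset\nabla_i$. Hence $\nabla_i$ is the closure of its interior, and it is convex.

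Let $x$ be a boundary point with a unique supporting hyperplane, and let $\beta$ be the outer normal. Suppose that $\ker\beta$ is not a wall. Then some chamber contains vectors $v,v'$ with $\beta(v)<0<\beta(v')$. For small $\epsilon>0$, the points $x-\epsilon v'$ and $x+\epsilon v$ lie in $\nabla_i$. This contradicts \eqref{star}. A convex body is the intersection of its supporting half-spaces at such points $x$. As there are finitely many walls, (2) follows.
\end{proof}

Define $\cH$, $M_C$ and $\cV_C$ as in the introduction, using only the full-dimensional $\nabla_i$. For the moment we keep all the $M_i$ in $\cM$. The arrangement $\cH$ is locally finite, since the walls are rational. Modulo $P$, it has finitely many alcoves and finitely many pairs of adjacent alcoves.

\begin{cor}\label{char p}
For $p\gg0$, the following hold for all chambers $\sigma$ and all alcoves $C,D$.
\begin{itemize}
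\item[$(1)$] $\cV_C$ has no nonzero right orthogonal on $\wh\cX_\sigma$.
\item[$(2)$] $H^{>0}(\cX_{\sigma,K},\sHom(\cM_C,\cM_D))=0$ if $C=D$, or if $C$ and $D$ are adjacent and $C\le_\sigma D$.
\end{itemize}
\end{cor}
\begin{proof}
Call a point of $V$ general if it lies neither on $\cH$ nor in any $P+\partial\nabla_i$. General points are dense. By \eqref{E} and Proposition \ref{polytope}\,(1), a general point $b\in C$ has a neighbourhood $\mathcal N$ such that
\[
\add\cE_\lambda=\add\cM_C\qquad\text{for all }\lambda\in P\cap p\mathcal N\text{ and }p\gg0 .
\]
Part (1) and the case $C=D$ now follow from Proposition \ref{Elambda}. If $C\le_\sigma D$ are adjacent, there are general points $b\in C$ and $b'\in D$ with $b'-b\in\sigma$. So Proposition \ref{Elambda}\,(1) applies again. Modulo $P$ there are only finitely many conditions, so one $p$ satisfies all of them.
\end{proof}

\subsection{Return to characteristic zero}
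Fix $p$ as in Corollary \ref{char p}, and let $\bW$ be the ring of Witt vectors of $K$. Since $O$ is smooth, the map $O\to K$ lifts to an embedding $O\to\bW$. To see this, lift \'etale coordinates to algebraically independent elements. The ring $\bW$ has the cardinality of the continuum, so there is an embedding $\bW\to\C$ over $O$.

\begin{proof}[Proof of Theorem \ref{main 1}]
\emph{Step 1: the modules.} The algebra $\End_Z(M)$ is maximal Cohen--Macaulay by Proposition \ref{split}. So $H^j(U_K,\sEnd M)=0$ for $j=1,2$. Therefore each vector bundle $M_i|_{U_K}$ lifts, $\wt\bT$-equivariantly and uniquely up to isomorphism, modulo every power of $p$. Take inverse limits of global sections in each $\wt P$-degree. By Lemma \ref{alg}, this gives finitely generated graded $\Gamma_\bW$-modules. Let $M_{i,\bW}$ be their reflexive hulls.

Apply the same limit to the endomorphism bundles. Since $H^1(U_K,\sEnd M)=0$, we obtain a $\bW$-flat graded algebra with reduction $\End_Z(M)$. In particular it is maximal Cohen--Macaulay. It agrees with $\End(M_\bW)$ near $U_K$, and every homogeneous prime divisor meets $U_K$. So the two algebras are equal. Extending scalars to $\C$ gives the modules $M_i$, and $M$ is modifying.

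\emph{Step 2: vanishing.} By Step 1, the sheaves $\sHom(\cM_C,\cM_D)$ on $\cX_{\sigma,\bW}$ are $\bW$-flat, and they reduce to the corresponding sheaves over $K$. By the graded Nakayama lemma, Corollary \ref{char p}\,(2) holds over $\bW$, and hence over $\C$.

\emph{Step 3: generation.} Let $\mathcal F=\cA_\sigma\otimes L^j$ on $\cX_{\sigma,\bW}$. Let $\cG$ be the cone of the counit
\[
\RHom(\cV_C,\mathcal F)\otimes^{\mathbf L}_{\Lambda_C}\cV_C\to\mathcal F .
\]
It is bounded above, has $\Gm$-equivariant coherent cohomology, and is right orthogonal to $\cV_C$. By base change and Corollary \ref{char p}\,(1), its derived pullback to $\wh\cX_\sigma$ is zero. So the support of its top cohomology sheaf misses the fibre over $(p,\m)$. By properness and equivariance this support is empty, so $\cG=0$.

As $j$ is arbitrary, $\cV_C$ is a compact generator, over $\bW$ and over $\C$. Thus it is a tilting object, and it gives the first equivalence in (2). In particular $\cV_C$ is a local generator. So we may discard those $M_i$ for which $\nabla_i$ has empty interior. This changes $\cA_\sigma$ only by a Morita equivalence.

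\emph{Step 4: the order.} For tilting objects, the relation $\Ext^{>0}(\cV,\cV')=0$ is transitive \cite[Theorem 2.11]{AI}. If $C\le_\sigma D$, then every step of a minimal gallery from $C$ to $D$ is increasing for $\le_\sigma$. So Step 2 implies (3).

\emph{Step 5: the algebras.} The map $\cX_\sigma\to\Spec\cR$ is small, so $H^0(\sHom(\cM_C,\cM_D))=T_{CD}$ for every $\sigma$. The sheaf $\sEnd(\cM_C)$ is maximal Cohen--Macaulay and self-dual, and it has no higher cohomology. Since the map is crepant, Grothendieck duality shows that $\Lambda_C$ is maximal Cohen--Macaulay.

The sheaves $\sHom(\cM_C,\cM_D)$ are flat over $\h$. So the tilting property and the vanishing in (3) pass to the central fibre, and $T_{CD}$ is flat over $\C[\h]$ whenever $C\le_\sigma D$. The algebra $\bar\Lambda_C$ is maximal Cohen--Macaulay over $R$, and it is the endomorphism algebra of a vector bundle on the smooth locus. Hence it is a modification algebra. This completes the proof of (1) and (2).

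If $X$ is smooth, then $Y_\sigma\subset U$. So $\cM$ is locally free by \cite[Theorem 4.4]{AG}, and $\coh\cA_\sigma\simeq\coh\cX_\sigma$. This gives (4).
\end{proof}

\section{Wall-crossing}

In this section we work over $\C$, except in the proof of Proposition \ref{finite}. Write
\[
\Psi_{C,\sigma}=\RHom_{\cA_\sigma}(\cV_C,-),\qquad\Phi_{CD}=\RHom_{\Lambda_C}(T_{CD},-).
\]

\subsection{The braid relations}
The \emph{Deligne groupoid} of $\cH$ has the alcoves as objects. It is generated by one arrow $C\to D$ for each ordered pair of adjacent alcoves. Its relations say that any two minimal galleries with the same source and target are equal. By Salvetti \cite{Sal}, it is equivalent to the fundamental groupoid of $\h\setminus\cH_\C$. Under this equivalence, the arrow $C\to D$ is a path through $V+\sqrt{-1}\,\sigma$, for any $\sigma$ with $C\le_\sigma D$.

\begin{proof}[Proof of Theorem \ref{main 2}]
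Suppose that $C\le_\sigma D$. By Theorem \ref{main 1}\,(3), we have $\Psi_{C,\sigma}\Psi_{D,\sigma}^{-1}\cong-\otimes^{\mathbf L}_{\Lambda_D}T_{CD}$. Taking right adjoints gives
\begin{equation}\label{Phi}
\Phi_{CD}\cong\Psi_{D,\sigma}\Psi_{C,\sigma}^{-1}.
\end{equation}
The left hand side does not depend on $\sigma$.

Given any $C$ and $D$, choose $b\in C$ and $b'\in D$ such that $b'-b$ lies in a chamber $\sigma$. Then $C\le_\sigma D$, so $\Phi_{CD}$ is an equivalence. A minimal gallery $C=C_0,\dots,C_m=D$ crosses exactly the hyperplanes that separate $C$ and $D$, each of them once. So $C_{j-1}\le_\sigma C_j$ for all $j$, and \eqref{Phi} gives
\[
\Phi_{C_{m-1}C_m}\cdots\Phi_{C_0C_1}\cong\Phi_{CD}.
\]
Thus the Deligne groupoid acts.

We have $M_{C+\chi}=M_C(\chi)$. This identifies $\Lambda_{C+\chi}$ with $\Lambda_C$, and $T_{C+\chi,D+\chi}$ with $T_{CD}$. So the action descends to $\mathsf K$. Part (1) follows from \eqref{Phi} and the identity $\Psi_{C+\chi,\sigma}=\Psi_{C,\sigma}(-\otimes\cL_{-\chi})$. The same arguments apply on the central fibre.

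We prove (2). Let $C$ and $D$ be adjacent. The inverse of the monodromy around their common hyperplane is the composite of $-\otimes^{\mathbf L}T_{CD}$ and $-\otimes^{\mathbf L}T_{DC}$. Both functors are right t-exact. If the monodromy has finite order, then their inverses are right t-exact too. In that case $T_{CD}$ and $T_{DC}$ are projective, so $\add\cV_C=\add\cV_D$. Finite order on the central fibre gives the same conclusion, because these bimodules are graded and flat over $\C[\h]$.

Suppose that this happens at every member of $\cH$ parallel to a given wall. Let $\sigma$ and $\sigma'$ be adjacent chambers separated by that wall. They co-orient all other members of $\cH$ in the same way. By transitivity, $C\le_\sigma D$ then implies $\Ext^{>0}_{\cA_{\sigma'}}(\cV_C,\cV_D)=0$.

Take $D=C+\chi$ with $\chi\in P\cap\sigma$. Since $\cO$ is a direct summand of $\sEnd(\cM_C)$, we obtain $H^{>0}(\cX_{\sigma'},\cL_\chi)=0$ for all such $\chi$. By Castelnuovo--Mumford regularity, a high power of $\cL_\chi$ is then globally generated on $\cX_{\sigma'}$. This is false, since $\chi\notin\bar\sigma'$.
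\end{proof}

\subsection{Finite group actions}
Assume that $X$ is smooth, so that $P=\Cl\cR$ and $\Gamma$ is factorial. Let $G$ be a finite group that acts on $\Spec\cR$ and commutes with $\Gm$. Assume that it preserves $\omega$, and that $\Spec\cR\to\h=\Cl(\cR)\otimes\C$ is equivariant. This holds for the Namikawa Weyl group \cite{Na3}. By universality, it also holds for the groups in Corollary \ref{main 3}\,(2).

\begin{prop}\label{finite}
The data in Theorem \ref{main 1} can be chosen so that $G$ preserves $\cH$, and $g_*N_C\cong N_{gC}$ for all $g\in G$ and all alcoves $C$.
\end{prop}
\begin{proof}
Each $g$ lifts to an automorphism $\wt g$ of $\Gamma$ that sends $\Gamma_\chi$ to $\Gamma_{g\chi}$. The form $\wt g^*\eta-\eta$ is $\bT$-invariant and vanishes on the orbits. So it descends to a form of weight $\ell$ on $\cX$, which is closed on the fibres over $\h$. As in the proof of Proposition \ref{symp}, $H^1_{\rm dR}(\cX/\h)$ is free, and it vanishes because the fibres have $b_1=0$. Hence the form equals $df+\sum c_j\,dh_j$, with $c_j\in\cR$ of weight zero. The $c_j$ are constants, so the form is exact.

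Enlarge $O$ accordingly. By Theorem \ref{BK}\,(2), $\wt g$ lifts to $\wh A$. Consider the automorphisms of $\wh A$ that act as an element of $\bT$ both modulo $\hbar$ and on the centre. They form an extension of $\bT$ by a pro-unipotent group, so any two splittings are conjugate. We may therefore choose the lift so that it sends $A_\chi$ to $A_{g\chi}$.

By Morita theory, $\wt g_*\bM\cong(\bM\otimes I)^{**}$ as graded modules, for a graded reflexive module $I$ of rank one. By Lemma \ref{gradable} and Step 1 above, $I$ lifts to $\Gamma_\bW$. Since $\Gamma$ is factorial, $\Gamma_\bW$ is factorial and $I$ is free. So $\wt g_*\bM$ is the shift of $\bM$ by some $\kappa_g\in P$. This element is unique, since the sets $\Omega_i$ are finite. Thus $\kappa$ is a cocycle, and it is a coboundary in $V$. After shifting the grading of $\bM$, we may assume that $\kappa$ is bounded independently of $p$.

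Now $G$ permutes the modules $M_i(\chi)$, and it permutes the sets $\chi+\Omega_i/p$ in the same way, up to an error $O(1/p)$. Pass to a subsequence of primes on which this permutation is constant. Then $G$ permutes the limits $\chi+\nabla_i$. So $\wt g_*M_C\cong M_{gC}$ over $K$. The lifts in Step 1 are unique, so the same holds over $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main 3}]
(1) Apply Proposition \ref{finite} to $W$. Each $g$ gives an equivalence $\add N_C\to\add N_{gC}$. Hence it gives an equivalence $\fmod\Lambda_C\to\fmod\Lambda_{gC}$, which preserves the central fibre. These equivalences are compatible with composition in $W$, with translation by $P$, and with the bimodules $T_{CD}$. So the action in Theorem \ref{main 2} descends to the orbifold $\mathsf K/W$.

(2) The group $G$ fixes an ample class $v$. The line $\R v$ is transverse to every member of $\cH$, so it meets an alcove $C$. This alcove is $G$-stable. By Proposition \ref{finite}, the $G$-equivariant bundle $\bigoplus_{g}g_*\bar\cM_C$ has the same additive closure as $\bar\cM_C$. It therefore gives a $G$-equivariant NCCR of $R$.

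The fixed locus of a nontrivial element of $G$ on the smooth locus of $\Spec R$ is symplectic, so it has codimension at least two. Thus the action is small. By \cite[Theorem 1.2]{Hir}, an equivariant NCCR for a small action induces an NCCR of the invariant ring.
\end{proof}

\begin{thebibliography}{KMV}
\bibitem[AI]{AI} T.~Aihara and O.~Iyama, \emph{Silting mutation in triangulated categories}, J. London Math. Soc. 85 (2012).
\bibitem[ABM]{ABM} R.~Anno, R.~Bezrukavnikov and I.~Mirkovi\'c, \emph{Stability conditions for Slodowy slices and real variations of stability}, Mosc. Math. J. 15 (2015).
\bibitem[AG]{AG} M.~Auslander and O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960).
\bibitem[Bea]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).
\bibitem[BST]{BST} G.~Bellamy, T.~Schedler and U.~Thiel, \emph{Hyperplane arrangements associated to symplectic quotient singularities}, Banach Center Publ. 116 (2018).
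\bibitem[BK]{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BR]{BR} R.~Bezrukavnikov and S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[BV]{BV} E.~Bogdanova and V.~Vologodsky, \emph{On the Bezrukavnikov--Kaledin quantization of symplectic varieties in characteristic $p$}, arXiv:2011.08259.
\bibitem[Bog]{Bog} D.~Boger, \emph{Groups actions, and D equivalences of categories of coherent sheaves of symplectic resolutions}, arXiv:1512.05735.
\bibitem[BPW]{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque 384 (2016).
\bibitem[DW]{DW} W.~Donovan and M.~Wemyss, \emph{Stringy K\"ahler moduli, mutation and monodromy}, arXiv:1907.10891.
\bibitem[ES]{ES} P.~Etingof and T.~Schedler, \emph{Poisson traces and $D$-modules on Poisson varieties}, Geom. Funct. Anal. 20 (2010).
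\bibitem[Fle]{Fle} H.~Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. 94 (1988).
\bibitem[HLS]{HLS} D.~Halpern-Leistner and S.~Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).
\bibitem[Har]{Har} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).
\bibitem[HH]{HH} W.~Hara and Y.~Hirano, \emph{Mutations of noncommutative crepant resolutions in geometric invariant theory}, arXiv:2310.11057.
\bibitem[Hir]{Hir} Y.~Hirano, \emph{Equivariant noncommutative crepant resolutions and $G$-maximal modifying modules}, arXiv:2610.11708.
\bibitem[IW1]{IW1} O.~Iyama and M.~Wemyss, \emph{Maximal modifications and Auslander--Reiten duality for non-isolated singularities}, Invent. Math. 197 (2014).
\bibitem[IW2]{IW2} O.~Iyama and M.~Wemyss, \emph{Singular derived categories of $\Q$-factorial terminalizations and maximal modification algebras}, Adv. Math. 261 (2014).
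\bibitem[IW3]{IW3} O.~Iyama and M.~Wemyss, \emph{Tits cone intersections and applications}, preprint.
\bibitem[Ka1]{Ka1} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[Ka2]{Ka2} D.~Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).
\bibitem[KMV]{KMV} B.~Keller, D.~Murfet and M.~Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. 147 (2011).
\bibitem[KT]{KT} D.~Kubrak and R.~Travkin, \emph{Resolutions with conical slices and descent for the Brauer group classes of certain central reductions of differential operators in characteristic $p$}, arXiv:1611.08340.
\bibitem[Lo1]{Lo1} I.~Losev, \emph{Derived equivalences for symplectic reflection algebras}, Int. Math. Res. Not. (2021).
\bibitem[Lo2]{Lo2} I.~Losev, \emph{Localization theorems for quantized symplectic resolutions}, arXiv:2103.11193.
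\bibitem[Na1]{Na1} Y.~Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008).
\bibitem[Na2]{Na2} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).
\bibitem[Na3]{Na3} Y.~Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).
\bibitem[SST]{SST} M.~Saito, B.~Sturmfels and N.~Takayama, \emph{Gr\"obner deformations of hypergeometric differential equations}, Springer, 2000.
\bibitem[Sal]{Sal} M.~Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. 88 (1987).
\bibitem[SV]{SV} \v S.~\v Spenko and M.~Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017).
\bibitem[VdB]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.
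\bibitem[Web]{Web} B.~Webster, \emph{Coherent sheaves and quantum Coulomb branches I}, arXiv:1905.04623.
\end{thebibliography}

\end{document}
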